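\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{fact}[definition]{Fact}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\oE}{\overline E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

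\title{Tame orders and the decision problem for lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lattices over a $\Z$-order in a semisimple algebra have a
decidable theory if and only if the order is tame. Both conditions are
equivalent to the finite generation of the monoids formed by the values of
pp-invariants. The same holds for finite modules over a finite ring. We
determine the finite groups $G$ for which the theory of $\Z G$-lattices is
decidable, confirming a conjecture of Toffalori.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

In \cite{GLT} Gregory, L'Innocente and Toffalori described the torsionfree part
of the Ziegler spectrum of an order of finite lattice representation type. They
deduced that the torsionfree modules over $\Z C(p)$ and over $\Z C(p^2)$ have
decidable theories, where $C(n)$ is the cyclic group of order $n$.

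The question behind this comes from the model theory of abelian-by-finite groups
\cite{MPT}: which finite groups $G$ have a decidable theory of integral
representations? Toffalori conjectured that the theory of $\Z G$-lattices is
undecidable exactly when these lattices are of wild type, and he proved the
undecidability half \cite{T1,T2,T3}. Baratella and Toffalori \cite{BT} proved
decidability for Klein's four group, while $C(8)$ is singled out in \cite{T3} as
the critical open case. There is a parallel problem for finite rings
\cite{PP,PT}, whose version for finite modules underlies the study of finitely
decidable varieties \cite{Id}. Both are forms of Prest's conjecture that
decidability should match tameness \cite{Pr1}; see \cite{Gr,GP} for algebras
over a field. The positive results just quoted rely on a detailed description of
the modules concerned.

In this paper we solve the problem for lattices over all orders, and for finite
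modules over all finite rings, without any such description. Let us introduce
the setting. Modules are right modules. The ring $\Lambda$ is either finite or a
$\Z$-order in a semisimple $\Q$-algebra. Accordingly $\CC_\Lambda$ denotes the
class of finite $\Lambda$-modules or the class of $\Lambda$-lattices, that is,
of $\Lambda$-modules which are free of finite rank over $\Z$. A subscript $p$
denotes $p$-adic completion. We measure representation type by counting
isomorphism classes.
\begin{itemize}
\item A finite ring is {\sl tame} if it has $2^{o(n^2)}$ modules of length at
most $n$.
\item A $\Z_p$-order is {\sl tame} if it has $2^{o(n^2)}$ lattices of rank at
most $n$, and a $\Z$-order is {\sl tame} if all its completions are.
\end{itemize}
So finite type counts as tame. For algebras over a finite field this is the
usual notion, see Remark \ref{usual}.

Our main result, Theorem \ref{main}, is that the following are equivalent.
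\begin{enumerate}
\item $\Lambda$ is tame.
\item For all pp-pairs $\phi_1/\psi_1,\ldots,\phi_n/\psi_n$ which are finite on
$\CC_\Lambda$, the tuples $(|\phi_i(M)/\psi_i(M)|)_{i\le n}$, with
$M\in\CC_\Lambda$, form a finitely generated monoid under multiplication.
\item The first order theory of $\CC_\Lambda$ is decidable.
\end{enumerate}
It follows (Theorem \ref{groups}) that the theory of $\Z G$-lattices is
decidable if and only if every Sylow $p$-subgroup of $G$ is cyclic of order at
most $p^2$, or is $C(8)$ or $C(2)^2$. The same condition governs the
crystallographic groups with point group $G$.

The heart of the paper is the implication from (1) to (2), with computable
generators. Finite generation is what allows us to pass from $\Z_p$ to $\Z$,
where the completions of a lattice must agree on a rational module of unbounded
rank. When $\Lambda$ is not tame, our proof also shows that the theory of all
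modules, and for an order that of all torsionfree modules, is undecidable. We do
not prove that these larger classes have decidable theories when $\Lambda$ is
tame.

Our reduction procedure is a version of those of Drozd \cite{Dr},
Crawley-Boevey \cite{CB1}, and Belitski\u{\i} and Sergeichuk \cite{Se}. Lattices
are brought into it as in \cite{DG}. The use of trees follows Ringel \cite{Ri2},
and the idea that modules over tame algebras can be cut into small pieces is due
to Elek \cite{El}. We shorten modules by a pumping argument in the spirit of
Parikh \cite{Pa}. The undecidability proof builds on Prest's treatment of
strictly wild algebras \cite{Pr3}.

The plan is as follows. In \S\ref{S-mat} we translate modules and lattices into
matrices and describe one step of the reduction. In \S\ref{S-wild} we treat the
case when some step is wild. In \S\ref{S-cut} we show that otherwise every large
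indecomposable matrix has a long chain of cuts of bounded rank. From this we
obtain finite generation in \S\ref{S-ramsey}. The final section contains the
main theorem and its application to group rings.

The model theory of modules that we need is in \cite{Pr1,Pr2}. For orders we
refer to \cite{CR,Re}, and for representations of species to \cite{DR,Ri1}.

\section{The role of matrices}\label{S-mat}

Until \S\ref{S-tame} we fix a prime $p$ and write $\|A\|=\log_p|A|$ for a finite
abelian $p$-group $A$. We work in one of two settings.
\begin{itemize}
\item[(M)] $\Lambda$ is a finite ring of $p$-power order, and $S_1=S_0=\Lambda$.
\item[(L)] $\Lambda$ is a $\Z_p$-order in a semisimple algebra,
$\Gamma\supseteq\Lambda$ is a maximal order, $k\ge1$ satisfies
$p^k\Gamma\subseteq\Lambda$, and $S_1=\Lambda/p^k\Gamma$, $S_0=\Gamma/p^k\Gamma$.
\end{itemize}
Put $S=S_1\times S_0$ and $r=\|S\|$. A finite projective $S$-module has the form
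$P=P_1\oplus P_0$. A {\sl link} $\ell:P\to P'$ is an $S_1$-linear map
$P_1\to P_0'$, extended by zero on $P_0$. Its {\sl rank} is
$\rk\ell=\|\ell(P)\|$. Rank is subadditive and does not increase under
composition with homomorphisms.

An {\sl object} is a pair $X=(P,f)$ with $f:P\to P$ a link, and its {\sl size}
is $\|P\|$. Given objects $X,X'$ and $g\in\Hom_S(P,P')$, we put
\[\delta g=f'g-gf,\qquad\text{so that}\qquad\delta(gh)=(\delta g)h+g\,\delta h.\]
The morphisms are the maps with $\delta g=0$. We also view an object as a
two-sorted structure $(P_1,P_0,f)$, so that pp-formulas make sense in it.

In case (M) all objects are called {\sl admissible}, and $M(X)=\coker f$. In
case (L), $X$ is {\sl admissible} if $f(P_1)S_0=P_0$. We then write $P_0=N/p^kN$
with $N$ a $\Gamma$-lattice, and let $M(X)$ be the preimage of $f(P_1)$ in $N$.
The {\sl trivial} objects are the direct sums of objects with $P_0=0$ and, in
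case (M), of objects with $f:P_1\to P_0$ bijective.

\begin{fact}\label{dict}
The map $X\mapsto M(X)$ is a bijection from the isomorphism classes of
admissible objects without nonzero trivial summands to those of finite modules,
respectively lattices. It changes size into length, respectively rank, up to a
bounded factor.
\end{fact}

\begin{proof}
The inverse takes a module to its minimal projective presentation. It takes a
lattice $M$ to the projective cover of $M/p^kM\Gamma$, followed by the inclusion
in $M\Gamma/p^kM\Gamma$.
\end{proof}

Fix an object $X=(P,f)$. Let $L^\flat$ consist of all links $P\to P$ in case
(M), and of those with image in $\rad P_0$ in case (L). Admissibility depends
only on $f$ modulo $L^\flat$.

A {\sl stage} of $X$ is the last term $L$ of a chain of groups
$L_0\supseteq L_1\supseteq\dots\supseteq L_t$, in which $L_0$ consists of all
links $P\to P$ and each $L_{s+1}$ is a bimodule over
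\[E_s=\{g\in\End_SP\mid\delta g\in L_s\}.\]
By induction $E_s$ is a ring. We write $E=E_t$, $J=\rad E$ and $\oE=E/J$.

An {\sl object over $L$} is an object $X'=(e'P^n,f')$, where $e'$ is an
idempotent matrix over $E$ and $f'-e'fe'$ is a matrix over $L$. For two such
objects, $L(X',X'')$ denotes the group of matrices $\ell=e''\ell e'$ over $L$.
We define $E(X',X'')$, $J(X',X'')$ and so on in the same way.

\begin{lemma}\label{over}
If $X',X''$ are objects over $L$, then an $S$-linear map $g$ between them lies
in $E(X',X'')$ if and only if $\delta g\in L(X',X'')$. In particular $L(X',X')$
is a stage of $X'$, with ring $E(X',X')$.
\end{lemma}

\begin{proof}
Suppose that $g$ is a matrix over $E_s$, with $s<t$. Since $e',e''$ commute with
$f$ modulo $L$, and $E_sL+LE_s\subseteq L_{s+1}$, we have
$f''g-gf'\equiv fg-gf$ modulo $L_{s+1}$. So $\delta g$ is a matrix over
$L_{s+1}$ exactly when $g$ is a matrix over $E_{s+1}$. Now use induction on $s$.
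\end{proof}

A {\sl step} is a pair $(L,L^+)$, where $L$ is a stage and $L^+$ is an
$E$-subbimodule of $L$ containing $JL+LJ$. We also require that
$L\subseteq L^\flat$ or $L^\flat\subseteq L^+$. Any stage comparable with
$L^\flat$ can be brought down to $0$ by finitely many steps: take
$L^+=JL+LJ+L^\flat$ while $L\supsetneq L^\flat$, and $L^+=JL+LJ$ afterwards.

Given a step, the product rule shows that $L^++\delta J$ is an $E$-bimodule. Put
\[\B=L/(L^++\delta J).\]
Then $\delta$ induces a derivation $\oE\to\B$. It is inner, because $\oE$ is a
separable $\F_p$-algebra. So we can choose $f^\circ\in f+L$ which commutes with
$E$ modulo $L^++\delta J$.

A {\sl representation} of the step is a finite $\oE$-module $V$ with a linear
map $v:V\to V\otimes_{\oE}\B$. For a linear map $g$ between representations we
again write $\delta g=v'g-gv$. These are the representations of a species. Its
{\sl vertices} are the conjugacy classes of primitive idempotents $e\in E$, with
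the finite fields $K_e=\bar e\oE\bar e$ and the bimodules
$\B(e,e')=\bar e'\B\bar e$. After a choice of basis, $v$ is a matrix with
entries in these bimodules.

An object $X'$ over $L$ gives the representation $V(X')$ on $\bar e'\oE{}^n$
whose map is the class of $f'-e'f^\circ e'$. We call $X'$ a {\sl realization} of
$V(X')$.

\begin{lemma}\label{red}
Every representation has a realization. For $g\in E(X',X'')$, the image of
$\delta g$ over $\B$ is $\delta\bar g$. Every morphism $V(X')\to V(X'')$ lifts
to some $g\in E(X',X'')$ with $\delta g\in L^+(X',X'')$.
\end{lemma}

\begin{proof}
For the first claim, lift an idempotent and a matrix. The second follows from
the choice of $f^\circ$. Hence any lift $g$ of a morphism has
$\delta g\in L^+(X',X'')+\delta J(X',X'')$, and we can correct $g$ by an element
of $J(X',X'')$.
\end{proof}

In particular the ring of the stage $L^+(X',X')$ maps onto $\End V(X')$ with
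nilpotent kernel.

\begin{lemma}\label{adm}
Suppose that $X$ is admissible. Let $V$ be an indecomposable representation
which is nonzero at a vertex $e$ with $\B\bar e\ne0$. Then every realization
$X'=(P',f')$ of $V$ is admissible.
\end{lemma}

\begin{proof}
We may assume that we are in case (L). If $L\subseteq L^\flat$, then modulo
$L^\flat$ the object $X'$ is a summand of a power of $X$. Let
$L^\flat\subseteq L^+$, and suppose that $X'$ is not admissible. There is a
nonzero idempotent $\eps\in\End P'_0$ such that $\delta\eps=-\eps f'$ has image
in $\rad P_0'$. It belongs to the ring of $L^+(X',X')$, which is local. So
$\eps=1$ and $P'_1=0$, contrary to $\B\bar e\ne0$.
\end{proof}

\begin{definition}
{\rm The {\sl type} $(a,b)$ of $\B(e,e')$ is the pair of its dimensions over
$K_{e'}$ and $K_e$. A {\sl wild step} is a step of an admissible object having
two distinct vertices for which $ab\ge5$.}
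\end{definition}

\section{Wild steps}\label{S-wild}

In this section $(L,L^+)$ is a wild step of $X$, with vertices $e,e'$. We only
consider representations which are supported on these two vertices and have all
their entries in $\B(e,e')$. They are the finite modules over a hereditary
$\F_p$-algebra $H$. By Lemma \ref{adm}, those without simple summands have
admissible realizations.

\begin{prop}\label{many}
If there is a wild step, then $\Lambda$ is not tame.
\end{prop}

\begin{proof}
As $ab>4$, there are positive integers $x,y$ such that
$c=xy\|\B(e,e')\|-x^2\|K_e\|-y^2\|K_{e'}\|$ is positive. Dividing the number of
matrices by the number of base changes, we find at least $p^{cn^2}$ non
isomorphic representations of dimension vector $(nx,ny)$. By Lemmas \ref{over}
and \ref{red}, non isomorphic representations have non isomorphic realizations.
Deleting simple summands, and then trivial ones, divides the count by at most a
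polynomial in $n$. Now apply Fact \ref{dict}.
\end{proof}

\begin{prop}\label{interp}
Suppose that there is a wild step, and let $n\ge1$. Then there are a finite
field $K$, a pp-pair $\Phi$ over $\Lambda$ and pp-definable subgroups
$\rho_1,\dots,\rho_n$ of $\Phi^2$ with the following property. Every finite
$K$-space with $n$ endomorphisms is isomorphic, as a group with $n$ relations,
to $(\Phi(M),\rho_1(M),\dots,\rho_n(M))$ for some finite module, respectively
lattice, $M$.

In case (L), $\Phi$ vanishes on $\Gamma$-lattices, and all these data are
pp-definable in the $\Gamma$-module $M\Gamma/p^kM\Gamma$ equipped with the image
of $M$.
\end{prop}

\begin{proof}
{\sl Step 1. An interpretation in objects.} For an arbitrary object
$Y=(P_Y,f_Y)$ define
\[E_0(Y)=\Hom_S(P,P_Y),\qquad
E_{s+1}(Y)=\{g\in E_s(Y)\mid\delta g\in E_s(Y)L_{s+1}\}.\]
These groups are pp-definable in $Y$. If $Y$ is over $L$, then
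$E(Y)=E_t(Y)$ equals $E(X,Y)$ by Lemma \ref{over}. In that case $V(Y)$ is
$E(Y)/E(Y)J$, with the map induced by $g\mapsto f_Yg-gf^\circ$. So fixed
pp-formulas define each $H$-module in each of its realizations.

Since $ab\ge5$, \cite[8.2]{CB2} gives a finite field $K_0$ and a bimodule,
finitely generated and free over $K_0\langle x,y\rangle$, which induces a fully
faithful functor from all $K_0\langle x,y\rangle$-modules to $H$-modules. By
Brenner's embedding \cite{Br} we may replace $K_0\langle x,y\rangle$ by
$R=K_0\langle x_0,\dots,x_n\rangle$. This means that there is a ring epimorphism
from $H$ to a matrix ring over $R$. The scalars of that ring are then
pp-definable over $H$ \cite[6.1.8]{Pr2}. The $H$-module attached to a finite
$R$-module $W$ has no simple summand: by fullness each of its nonzero summands
comes from an $R$-module, and so is nonzero at both vertices. Let $X_W$ be an
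admissible realization of it. We have found a pp-pair $\Psi$ and pp-relations
$\rho_0,\dots,\rho_n$ on $\Psi$ which define $(W,x_0,\dots,x_n)$ in $X_W$.

\smallskip
{\sl Step 2. Removing finitely many objects.} Let $X^*$ be the sum of the
indecomposable trivial objects and, in case (L), of the objects attached to the
indecomposable $\Gamma$-lattices. Choose $d>\|\Psi(X^*)\|$. Let $\Psi_1$ be the
domain of the relation $\rho_0^d$, and let $\Psi_2(Y)$ be the sum of the images
of $\Psi_1(X^*)$ under all morphisms $X^*\to Y$. Then $\Phi=\Psi_1/\Psi_2$ is a
pp-pair which vanishes on $X^*$. We give it the induced relations $\rho_i$.

Let $K\supseteq K_0$ be a finite field containing an element of degree at least
$d$ over $\F_p$. Given a $K$-space $W$ with endomorphisms $x_1,\dots,x_n$, let
$x_0$ act as this element. Then $\Psi_1(X_W)=W$. If $w$ lies in the image of
$\Psi_1(X^*)$ under one morphism, then $w,x_0w,\dots,x_0^{d-1}w$ lie in a
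quotient of $\Psi(X^*)$. So they are dependent over $\F_p$, and $w=0$. Hence
$\Phi(X_W)=W$.

\smallskip
{\sl Step 3. Passing to modules.} Every finite structure $N_1\to N_0$ has a map
to an object through which all its maps to objects factor. To build it, take a
left approximation $N_1\to P_1$ by a projective $S_1$-module, form the pushout
of $N_0\leftarrow N_1\otimes S_0\to P_1\otimes S_0$, and approximate this by a
projective $S_0$-module. So pp-formulas have free realizations among objects.
Consequently $\Phi$ is the cokernel of a map $\Hom(Y_1,-)\to\Hom(Y_0,-)$ of
representable functors, and each $\rho_i$ is the image of a representable
functor.

As $\Phi$ vanishes on trivial objects, we may take each $\Hom(Y_j,Y)$ modulo the
maps which factor through trivial objects. Let $Y$ be admissible and $M=M(Y)$.
In case (M) this quotient is $\Hom_\Lambda(M(Y_j),M)$. In case (L), writing
$Y_j=(P',f')$, it is the group of $\Gamma$-maps $P_0'\to M\Gamma/p^kM\Gamma$
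which send $f'(P_1')$ into the image of $M$. Both are pp-definable in the
required way. Finally $M\Gamma\cong p^kM\Gamma\subseteq M$ is pp-definable in
$M$.
\end{proof}

\section{Cutting large modules}\label{S-cut}

Throughout this section and the next we assume that there is no wild step. We
first draw two consequences. The first says that a representation with a large
endomorphism field cannot be linked to a small object at any later stage.

\begin{lemma}\label{generic}
Let $(L,L^+)$ be a step. Let $U$ be a representation whose realizations are
admissible and such that $K=\End U$ is a field. Then $U$ has a realization
$\tilde U$ such that
\[L^+(\tilde U,Y)\subseteq\delta E(\tilde U,Y),\qquad
L^+(Y,\tilde U)\subseteq\delta E(Y,\tilde U)\]
for every admissible object $Y$ over $L$ with $|\End_SP_Y|^4<|K|$.
\end{lemma}

\begin{proof}
Start with any realization $\tilde U$. The ring of $L^+(\tilde U,\tilde U)$ is
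local with residue field $K$. Descend by steps to $0$, replacing at each step
the link of $\tilde U$ by the corresponding $f^\circ$. By Lemma \ref{over} this
does not alter the rings already met, and by Lemma \ref{red} the next ring still
maps onto $K$. In the end $\End\tilde U$ maps onto $K$.

Let $X'=\tilde U\oplus Y$, and let $\eps$ be the projection on $\tilde U$.
Descend from $L^+(X',X')$ to $0$ by steps $(L_s,L_{s+1})$. In each ring $E_s$
the idempotent $\eps$ is primitive, with field $K$. A primitive idempotent
$e\le1-\eps$ has $|K_e|^4<|K|$, so a nonzero bimodule between $e$ and $\eps$
would have dimension at least $5$ over $K_e$. As no step is wild,
\[(1-\eps)L_s\eps\subseteq(1-\eps)L_{s+1}\eps+\delta\big((1-\eps)J_s\eps\big)\]
for every $s$. This gives the first inclusion, and the second is symmetric.
\end{proof}

\begin{lemma}\label{loops}
Suppose that, in a step of an admissible object, $\B$ is concentrated at a
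single vertex $e$. Then $\B(e,e)$ has dimension at most $1$ over $K_e$.
\end{lemma}

\begin{proof}
Otherwise $\B=\B_1\oplus\B_2$, with $\B_1$ simple and $\B_2\ne0$. The
representations of $\B_1$ at $e$ are the finite modules over a skew polynomial
ring $K_e[x;\sigma]$. Take simple ones $V_1=K_e$, with $x=0$, and $V_2$, of
dimension at least $5$. Let $X'$ be the sum of realizations of $V_1$ and $V_2$.
It is admissible by Lemma \ref{adm}. The preimages of $\B_2$ and of $0$ in
$L(X',X')$ form a step, with the two vertices $V_1$ and $V_2$. The bimodule
$\Hom(V_1,V_2\otimes\B_2)$ between them has dimension at least $5$ over
$\End V_1=K_e$, a contradiction.
\end{proof}

We will use steps in which $\B(e,e')\ne0$ for at most one pair of vertices. If
$e\ne e'$, the type is $(1,n)$ or $(n,1)$ with $n\le4$, or $(2,2)$. Let us
recall from \cite{DR,Ri1} what the representations are.

For $ab\le3$ there are finitely many indecomposables, and we call none of them
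regular. For $ab=4$ the indecomposables supported on $e,e'$ are preprojective,
{\sl regular} or preinjective, according as their defect is negative, zero or
positive. There are no nonzero morphisms from one of these classes to an earlier
one. The regular representations form an abelian category whose indecomposables
are uniserial. If $e=e'$ we speak of a {\sl loop}. Then we call all the
representations supported at $e$ {\sl regular}; they are the finite
$K_e[x;\sigma]$-modules. In every case a non regular indecomposable is
determined by its dimension vector, has a field as its endomorphism ring, and
lies on no cycle of nonzero non invertible morphisms between indecomposables.

For a loop and for $ab=4$ there are simple regular representations with
arbitrarily large endomorphism fields. For a loop, let a central power of $x$
satisfy an irreducible polynomial of large degree. For $ab=4$ the species
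becomes a union of extended Dynkin quivers over $\overline{\F}_p$. These have
infinitely many simple regular representations of the same dimension, and the
sum of a long Galois orbit descends to $\F_p$.

Let $\Omega$ generate $\B(e,e')$ as an abelian group, and in the case of a loop
fix some $\beta\in\B(e,e)$. A {\sl forest matrix} is the matrix of a
representation whose nonzero off-diagonal entries lie in $\Omega$ and form a
graph without cycles. At a loop we require the diagonal entries to be $\beta$.
The {\sl weight} of a matrix over $\B$ is the least number of terms in an
expression $\sum_i x_i\omega_iy_i$ for it, where $\omega_i\in\Omega$, $x_i$ is a
column over $K_{e'}$ and $y_i$ is a row over $K_e$. A matrix with only one
nonzero column has weight at most $4$.

\begin{lemma}\label{species}
Let $W$ be an indecomposable representation.
\begin{itemize}
\item[(a)] If $W$ is not regular, it is given by a forest matrix.
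\item[(b)] If $W$ is regular, it is given by the sum of a forest matrix and a
matrix of weight at most $16$.
\item[(c)] If $W$ is regular and $U$ is simple regular with $|U|>|W|$, then for
some $c$ there are an injective linear map $\kappa:W\to U^c$ and a surjective
linear map $\kappa^*:U^c\to W$ such that $\delta\kappa$ and $\delta\kappa^*$
have weight at most $16$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $W$ is not simple, so that $e\ne e'$. By transposition we
may assume that the type is $(2,2)$ or $(1,n)$. In the latter case a
representation of dimension vector $(x,y)$ is a $K_e$-linear map
$K_e^x\to K_{e'}^y$, where $[K_{e'}:K_e]=n$. For $x\le n$, any $x$ elements of
$\Omega$ which are independent over $K_e$ give an indecomposable of dimension
vector $(x,1)$.

Suppose that $W_1,W_2$ have forest matrices and that $\Ext^1(W_2,W_1)\ne0$. This
group is generated by matrices with a single nonzero entry, taken from $\Omega$.
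So some non split extension has a forest matrix. Suppose moreover that $W_1,W_2$
are the non regular end terms of an almost split sequence. Then the group has
dimension one over $\End W_1$, so that extension is the middle term of the
sequence. This settles $n\le3$: the only remaining indecomposable has $n=3$ and
dimension vector $(3,2)$, and it is the middle term between $(1,1)$ and $(2,1)$.

Let $ab=4$. The defect is $x-y$ for type $(2,2)$ and $x-2y$ for type $(1,4)$.
There is a simple regular $W_2$ with a forest matrix, of dimension vector
$(1,1)$ or $(2,1)$ respectively. If $W_1$ is indecomposable of defect $-1$, then
$\Ext^1(W_2,W_1)\ne0$ by the Euler form. A non split extension has no
preinjective summand. It has no regular summand either, since this would map
isomorphically onto $W_2$. Being preprojective of defect $-1$, it is
indecomposable. By induction we obtain all the indecomposables of defect $-1$,
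and dually those of defect $1$. The remaining ones occur for type $(1,4)$ and
have defect $\pm2$. They are simple, or are middle terms of almost split
sequences whose ends have defect $\pm1$.

(b) and (c). By transposition it is enough to find $\kappa$. Consider first a
loop, and let $0\ne\omega\in\Omega$. The module $W$ is cyclic, because
$K_e[x;\sigma]$ is a principal ideal domain. Starting from a generator $w_1$,
the rule $v(w_i)=w_i\otimes\beta+w_{i+1}\otimes\omega$ defines a basis. It gives
a forest matrix, apart from the last column. Let $\kappa$ send this basis to the
beginning of a similar basis of $U$. Only the last column of $\delta\kappa$ can
be nonzero.

Now let $ab=4$. Take a morphism from $W$ to an indecomposable injective which is
nonzero on the regular socle of $W$. Its kernel $W^\circ$ is preprojective, and
$W/W^\circ$ has dimension at most $4$ at $e$. So (b) follows from (a).

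Let $W'$ be the common kernel of all morphisms $W^\circ\to U$. Then $W^\circ/W'$
embeds in a power of $U$ and is smaller than $U$, so it is preprojective. It has
as many morphisms to $U$ as $W^\circ$ has, so by the Euler form it has the same
defect. Thus $W'$ is preprojective of defect zero, that is, $W'=0$. Hence
$W^\circ$ embeds in some $U^c$. After increasing $c$ we can extend this
embedding to an injective linear map $\kappa$ on $W$. At most four columns of
$\delta\kappa$ are nonzero.
\end{proof}

Now fix an indecomposable admissible object $X=(P,f)$. We construct stages
$L_0\supset L_1\supset\dots\supset L_\tau=0$, each equipped with a {\sl flag}.
The flag at stage $t$ is a chain of $E_t$-stable $S$-submodules
$P=F_0\supseteq F_1\supseteq\dots\supseteq\rad P$ whose factors are semisimple
and isotypic over $E_t$. At stage $0$ we use the isotypic components of
$P/\rad P$. Put
\[\fp_t=\{g\in\End_SP\mid gF_i\subseteq F_i\text{ for all }i\},\qquad
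\fn_t=\{g\in\fp_t\mid gF_i\subseteq F_{i+1}\text{ for all }i\}.\]
Then $E_t\subseteq\fp_t$ and $J_t\subseteq\fn_t$. The ideal $\fn_t$ is
nilpotent, and $\fp_t/\fn_t=\prod_i\End_S(F_i/F_{i+1})$. In particular a
primitive idempotent of $\fp_t$ has an indecomposable image, of size at most
$r$.

Inductively, $L_t$ is a $\fp_t$-bimodule. Let $L_{t+1}$ be a maximal
$\fp_t$-subbimodule, chosen to contain $L^\flat$ if $L_t\supsetneq L^\flat$.
Then
\begin{equation}\label{nil}
\fn_tL_t+L_t\fn_t\subseteq L_{t+1},
\end{equation}
so $(L_t,L_{t+1})$ is a step. On each side, $E_t$ acts on $L_t/L_{t+1}$ through
its action on one factor of the flag. Hence $\B(e,e')\neq0$ for at most one pair
of vertices.

Consider $V=V(X)$, whose underlying module is $\oE=\oE_t$. We sort its
indecomposable summands into classes: one class for each non regular isomorphism
type, and one for all the regular summands. We order the classes so that no
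nonzero morphism goes backwards, and so that only preinjectives follow the
regular class. The sums over final segments form a chain of right ideals of
$\oE$ which are stable under $\End V$. Let
$I^{\rm reg}\supseteq I^{\rm inj}$ be the two terms whose quotient is the
regular part, and insert between them a composition series of
$(\End V,\oE)$-bimodules. Call the resulting chain
$\oE=I_0\supset I_1\supset\dots\supset0$. Its factors are semisimple and
isotypic over $\End V$.

We obtain the flag at stage $t+1$ by refining each factor
$\overline F=F_i/F_{i+1}$ by the submodules $I_j\overline F$. Thus
\[\fp_{t+1}\subseteq\fp_t,\qquad\fn_t\subseteq\fn_{t+1}.\]

A {\sl piece} of stage $t$ is a primitive idempotent $e$ of $E_t$, and its size
is $\|eP\|$. A piece $e$ of stage $t+1$ is {\sl special} if the indecomposable
representation $\bar eV$ is regular. In that case $(eP,f')$ is admissible for
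every $f'\equiv efe$ modulo $L_{t+1}$, by Lemma \ref{adm}. An {\sl atom} is a
special piece or a piece of stage $0$.

\begin{lemma}\label{flags}
Let $e$ be a piece of stage $t+1$. It is a sum of orthogonal pieces $e_\alpha$
of stage $t$ such that $e_\alpha\fp_te_\alpha\subseteq\fp_{t+1}$. If $e$ is not
special, then $e\fp_te\subseteq\fp_{t+1}$.
\end{lemma}

\begin{proof}
Let $\eps\in E_t$ be an idempotent such that, for each $j$, either
$\bar\eps I_j=0$ or $\bar\eps\oE\subseteq I_j$. An element of $\eps\fp_t\eps$
then either kills $I_j\overline F$ or maps $\overline F$ into it. So
$\eps\fp_t\eps\subseteq\fp_{t+1}$.

This applies to $e$ if it is not special, since $\bar eV$ belongs to a class
which was not subdivided. In general, write $\bar e\oE$ as a direct sum of
simple right ideals in such a way that each $\bar eI_j$ is a sum of some of
them, and lift the corresponding idempotents.
\end{proof}

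Say that an object $(P',f')$ is a {\sl forest} on the orthogonal idempotents
$\eps_\alpha$, of sum $1$, if the nonzero links $\eps_\beta f'\eps_\alpha$ with
$\alpha\ne\beta$ have rank at most $r$ and form a graph without cycles or double
edges.

\begin{lemma}\label{forest}
Let $e$ be a piece of stage $t$.
\begin{itemize}
\item[(a)] Modulo $L_t$, the link $efe$ is congruent to a forest on atoms of
stages at most $t$, all lying in $\fp_t$.
\item[(b)] If $e$ is special, $efe$ is also congruent to the sum of a link of
rank at most $16r$ and a forest on atoms of stages less than $t$.
\end{itemize}
\end{lemma}

\begin{proof}
If $e$ is an atom, (a) is trivial. We argue by induction, and let $e$ have stage
$t+1$. For each vertex of the step $(L_t,L_{t+1})$, choose a piece together with
a forest as in (a). This gives an object over $L_t$ which realizes a
one-dimensional representation. At a loop, let $\beta$ be its entry.

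Consider the links in $\eps'L_t\eps$, where $\eps,\eps'$ are primitive
idempotents of $\fp_t$ lying under atoms of the chosen forests. They belong to
$L_t$, have rank at most $r$, and each of them joins just two atoms. Their
classes generate the bimodule of the step, and we take them as $\Omega$.

Apply Lemma \ref{species} to $\bar eV$. Replace each basis vector by a copy of
the chosen forest, and each element of $\Omega$ by its link. We get a
realization $(P',f')$ of $\bar eV$ which is a forest if $e$ is not special, and
otherwise is a forest plus a link of rank at most $16r$. By Lemma \ref{red}
there is an isomorphism $g:P'\to eP$, with entries in $E_t$, such that
$gf'g^{-1}\equiv efe$ modulo $L_{t+1}$.

Conjugation by $g$ carries a copy of an atom of stage $s$ to an equivalent
idempotent of $E_s$, hence to an atom of stage $s$. This atom lies in $e\fp_te$,
which is contained in $\fp_{t+1}$ if $e$ is not special.
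\end{proof}

The next lemma is the key point. It says that a special piece is a direct
summand up to an error of bounded rank, and it controls where the error occurs.

\begin{lemma}\label{ports}
Let $e$ be a special piece of stage $t+1$. There are subgroups $A(e)$ and $R(e)$
of $eP$, with $\|eP/A(e)\|\le16r$ and $\|R(e)\|\le16r$, having the following
property. Suppose that
\begin{itemize}
\item $W=(eP,f_e)$, where $f_e\equiv efe$ modulo $L_{t+1}$;
\item $Y=(e'P,e'fe')$ is admissible, where $e'\ge e$ is an idempotent of
$E_{t+1}$;
\item $u\in e+e\fn_te$.
\end{itemize}
Then there are maps $\iota\in e+e'\fn_{t+1}e$ from $W$ to $Y$ and
$\pi\in e+e\fn_{t+1}e'$ from $Y$ to $W$ such that $(\delta\iota)u$ vanishes on
$A(e)$ and $u\,\delta\pi$ has image in $R(e)$.
\end{lemma}

\begin{proof}
We work with the step $(L_t,L_{t+1})$. Choose a simple regular $U$ with
$|\End U|>|\End_SP|^4$, and let $\tilde U$ be given by Lemma \ref{generic}.
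Since $|U|>|V|$, there are no nonzero morphisms, in either direction, between
$U$ and the regular summands of $V$. Apply Lemma \ref{species}(c) to $\bar eV$,
with $\Omega$ as in the last proof. Lift $\delta\kappa$ and $\delta\kappa^*$ to
links $D\in L_t(W,\tilde U^c)$ and $D^*\in L_t(\tilde U^c,W)$ of rank at most
$16r$. These choices do not depend on $f_e$, $e'$ or $u$. Let $A(e)$ be the
kernel of $D$, and $R(e)$ the image of $D^*$.

Lift $\kappa$ to $k_0\in E_t(W,\tilde U^c)$. By \eqref{nil}, $Du^{-1}\equiv D$
modulo $L_{t+1}$. Hence $\delta k_0-Du^{-1}$ vanishes over $\B$, and by Lemma
\ref{generic} it equals $\delta j$ for some $j\in E_t(W,\tilde U^c)$. Then
$\bar j$ is a morphism $\bar eV\to U^c$, so it is zero. Thus $k_1=k_0-j$ lifts
$\kappa$, has a left inverse $k_2$ with entries in $E_t$, and satisfies
$\delta k_1=Du^{-1}$.

Regard $e$ as a map from $W$ to $Y$. Then $\ell=\delta e=e'fe-f_e$ lies in
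$L_{t+1}(W,Y)$. By Lemma \ref{generic}, $\ell k_2=\delta g$ for some
$g\in E_t(\tilde U^c,Y)$. Put $\iota=e-gk_1$. We get
\[\delta\iota=\ell-\ell k_2k_1-gDu^{-1}=-gDu^{-1},\]
so $(\delta\iota)u$ vanishes on $A(e)$.

The morphism $\bar g$ has image in $I^{\rm inj}$, and $\bar eI^{\rm inj}=0$. So
$\overline{gk_1}$ maps $\oE$ into $I^{\rm inj}$ and kills $I^{\rm inj}$.
Therefore $gk_1\in\fn_{t+1}$.

Symmetrically, lift $\kappa^*$ to $k_1^*$ with $\delta k_1^*=u^{-1}D^*$, and
obtain $\pi=e-k_1^*g^*$ with $\delta\pi=-u^{-1}D^*g^*$. Here $\bar g^*$ is a
morphism to $U^c$, so it kills $I^{\rm reg}$. Since
$\bar e\oE\subseteq I^{\rm reg}$, we have $k_1^*g^*\in\fn_{t+1}$.
\end{proof}

Put $w=100r$. A {\sl $T$-chain} in an object $(P,f)$ is a chain of idempotents
$\eps_1<\dots<\eps_T$ of $\End_SP$ such that $\rk\delta\eps_i\le w$ for all $i$.
What matters is that $w$ does not depend on $T$.

\begin{theorem}\label{chains}
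From $p$, $r$ and $T$ one can compute a number $s$ such that every
indecomposable admissible object of size greater than $s$ has a $T$-chain.
\end{theorem}

\begin{proof}
We keep the above notation, suppose that $X$ has no $T$-chain, and bound its
size.

\smallskip
{\sl Step 1. Forests.} There is a computable increasing function
$\gamma(a)\ge a$ such that a forest of size greater than $\gamma(a)$, on
idempotents of size at most $a$, has a $T$-chain with $\rk\delta\eps_i\le r$.

Indeed, a large forest has many components, or a long path, or a vertex of large
degree. The first case is clear, and in the second we cut at the edges of the
path. In the third, the vertex has at most $2^{p^a}$ subgroups. So there are $T$
links leaving it with the same kernel, or $T$ links entering it with the same
image. We take increasing unions of the corresponding branches.

\smallskip
{\sl Step 2. One special piece.} Let $e$ be special, and suppose that the atoms
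in Lemma \ref{forest}(b) have size at most $a$. We claim that $e$ has size at
most $\gamma(a)$.

Let $f_e$ be the link given by that lemma. If the claim fails, Step 1 gives a
chain $\eps_1<\dots<\eps_T$ in $(eP,f_e)$ with $\rk\delta\eps_i\le33r$. Apply
Lemma \ref{ports} with $Y=X$ and $u=e$. Then $\pi\iota$ is invertible on $eP$,
and $\pi'=(\pi\iota)^{-1}\pi$ has $\rk\delta\pi'\le48r$, while
$\rk\delta\iota\le16r$. So the idempotents $\iota\eps_i\pi'$ form a $T$-chain in
$X$, a contradiction.

\smallskip
{\sl Step 3. Nested special pieces.} As $X$ is indecomposable, $1$ is a piece of
the last stage $\tau$. Decompose it repeatedly by Lemma \ref{flags}, down to
stage $0$, and call the pieces so obtained {\sl chosen}. By descending
induction, a chosen piece $e$ of stage $t$ satisfies
$e\fp_te\subseteq\fp_\tau$. In particular all chosen pieces lie in $\fp_\tau$.

The {\sl depth} of a chosen special piece $e$ is the greatest length $d$ of a
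chain $e_1<\dots<e_d=e$ of such pieces. Put $a_0=r$ and $a_{d+1}=\gamma(a_d)$.
Then a piece $e$ of depth $d$ has size at most $a_d$. To see this, consider the
first stage at which $e$ is special. An atom of an earlier stage under $e$ is
conjugate to a chosen atom under $e$, and that one has stage $0$ or depth less
than $d$. So Step 2 applies.

Choose $N$ with the following property. Whenever the pairs $i<j\le N$ are
coloured, with at most $4^{p^{a_i}}$ colours for each $i$, there is a set of $T$
indices on which the colour depends only on $i$. Such an $N$ exists by the
pigeonhole principle and K\"onig's lemma, and it can be found by search.

If all depths are less than $N$, then $X$ has size at most $a_N$, by Lemma
\ref{forest}(a) and Step 1. So it remains to rule out a chain $e_1<\dots<e_N$ in
which $e_i$ has depth $i$. Colour the pair $i<j$ by the two subgroups
$A(e_j)\cap e_iP$ and $e_iR(e_j)$ of $e_iP$. Passing to a subsequence, we get
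chosen special pieces $e_1<\dots<e_T$, of stages $t_1<\dots<t_T$, for which
these subgroups do not depend on $j>i$.

\smallskip
{\sl Step 4. Making the cuts compatible.} Put $e_{T+1}=1$ and $f_j=e_jfe_j$. We
define automorphisms $u_j,v_j$ of $e_jP$, starting with $u_1=v_1=e_1$. Apply
Lemma \ref{ports} to $(e_jP,f_j)$ and $(e_{j+1}P,f_{j+1})$. Take $\iota_j$ for
$u=u_j$ and $\pi_j$ for $u=v_j$, and set
\[u_{j+1}=\iota_ju_j+e_{j+1}-e_j,\qquad v_{j+1}=v_j\pi_j+e_{j+1}-e_j.\]
Both lie in $e_{j+1}+\fn_{t_j}$, and $\fn_{t_j}\subseteq\fn_{t_{j+1}-1}$, so the
construction can continue. With $g_j=u_j^{-1}f_ju_j$ and $h_j=v_jf_jv_j^{-1}$ we
have
\[g_{j+1}e_j-g_j=u_{j+1}^{-1}(\delta\iota_j)u_j,\qquad
e_jh_{j+1}-h_j=-v_j(\delta\pi_j)v_{j+1}^{-1}.\]
Write $u,v,g,h$ for the terms of index $T+1$. Then $g$ agrees with $g_i$ on
$\bigcap_{j\ge i}A(e_j)$, and $e_ih-h_i$ has image in $\sum_{j\ge i}e_iR(e_j)$.
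By the choice of the subsequence,
\begin{equation}\label{two}
\rk\,(1-e_i)ge_i\le32r,\qquad\rk\,e_ih(1-e_i)\le32r.
\end{equation}

Since $vu\in1+\fn_\tau$ and $e_i\in\fp_\tau$, the map $e_ivue_i$ is invertible
on $e_iP$. Hence
\[P=ue_iP\oplus v^{-1}(1-e_i)P.\]
Let $\eps_i$ be the projection on the first summand. The first summands increase
with $i$ and the second ones decrease, so $\eps_1<\dots<\eps_T$. The links
$(1-\eps_i)f\eps_i$ and $\eps_if(1-\eps_i)$ factor through the two links in
\eqref{two}. Their difference is $\delta\eps_i$, which therefore has rank at
most $64r$. This is a $T$-chain, a contradiction.
\end{proof}

\begin{cor}\label{few}
If there is no wild step, then $\Lambda$ is tame.
\end{cor}

\begin{proof}
Let $\nu(n)$ be the number of admissible objects of size $n$, and fix $T$. If
$n$ is large, such an object has at least $2T$ indecomposable summands or has a
$(2T+1)$-chain. So up to a link of rank at most $2w$ it is a sum of two objects,
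of sizes $n_1,n_2\ge T$. Each of these becomes admissible when we add $S_1^w$ to
its first component and extend its link suitably. The original object can be
recovered from the two enlarged ones in at most $p^{C'n}$ ways, with $C'$
independent of $T$. With $C=w\|S_1\|$ we get
\[\nu(n)\le p^{C'n}\sum_{n_1+n_2=n,\ n_i\ge T}\nu(n_1+C)\,\nu(n_2+C).\]
Here $(n_1+C)^2+(n_2+C)^2\le n^2-(T-4C)n$.

Given $\eta>0$, choose $T$ such that $\eta(T-4C)\ge C'+1$. Induction then gives
$\log_p\nu(n)\le\eta n^2+C''(n-3C)$ for all $n>3C$, where $C''$ is chosen to
cover the small values of $n$. Now apply Fact \ref{dict}.
\end{proof}

\section{Applications of Ramsey's Theorem}\label{S-ramsey}

A {\sl system} $\theta$ is given by a matrix $A$ over $S_1$ and matrices $B,C$
over $S_0$. Its group of solutions in an object $X$ is
\[\theta(X)=\{(\mathbf x,\mathbf y)\in P_1^a\times P_0^b\mid
\mathbf xA=0,\ f(\mathbf x)B+\mathbf yC=0\}.\]
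A pp-definable subgroup is a projection of such a group, and the kernel of the
projection is again given by a system. So for every pp-pair,
$\|\phi(X)/\psi(X)\|$ is a fixed integer combination of numbers $\|\theta(X)\|$.

Fix systems $\theta_1,\dots,\theta_n$, and put
$h(X)=(\|\theta_i(X)\|)_i\in\N^n$. We include among them a system which gives
the size and, in case (L), the systems needed to express $\|P_0/f(P_1)S_0\|$.

\begin{lemma}\label{pump}
Given $m\ge1$ one can compute $T$ with the following property. If an admissible
object $X$ has a $T$-chain, then there are admissible objects $X'$ and $Y$, both
smaller than $X$, and a vector $v\in m\N^n$ such that
\[h(X)=h(X')+v,\qquad h(Y)=2v.\]
\end{lemma}

\begin{proof}
Let $\eps_1<\dots<\eps_T$ be the chain. Dropping a term, we may assume that
$\eps_1\ne0$. Put
\[Z_i^+=(1-\eps_i)f\eps_iP,\qquad Z_i^-=\eps_if(1-\eps_i)P,\qquad
Z_i=Z_i^+\oplus Z_i^-.\]
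The $S_1$-modules $Z_i^\pm$ have order at most $p^w$. We identify each of them
with a fixed representative of its isomorphism class.

For $i<j$ let $q=\eps_j-\eps_i$ and $Q=qP$. The {\sl segment} $[i,j]$ consists
of $Q$, $Z_i$, $Z_j$ and the linear maps occurring in
\begin{equation}\label{seg}
z_j^+=\alpha^+z_i^++\beta^+x,\qquad z_i^-=\alpha^-z_j^-+\beta^-x,\qquad
x'=qfx+qz_i^++qz_j^-.
\end{equation}
Here $x\in Q_1$ is the input, $x'\in Q_0$ is the output, and
\[\alpha^+=1-\eps_j,\quad\beta^+=(1-\eps_j)f,\quad\alpha^-=\eps_i,\quad
\beta^-=\eps_if.\]
Any two data of this form whose adjacent end modules agree can be composed, by
eliminating the middle variables $z^\pm$. The composite of $[i,j]$ and $[j,l]$
is $[i,l]$. A datum with zero end modules is an object, whose link is
$x\mapsto x'$. The object $X$ is the segment between the idempotents $0$ and
$1$.

A solution of a system $\theta$ in $[i,j]$ is a tuple
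$(\mathbf x,\mathbf y,\mathbf z_i,\mathbf z_j)$ which satisfies the first two
equations of \eqref{seg}, and satisfies $\theta$ with $f(\mathbf x)$ replaced by
the output $\mathbf x'$. Let $\rho_{ij}\subseteq Z_i^a\times Z_j^a$ be the
projection of the group of solutions, and let $p^{\mu_{ij}}$ be the order of the
kernel of this projection. A solution in a composite is a pair of solutions
which agree in the middle. Hence $\rho_{il}$ is the composite of the relations
$\rho_{ij}$ and $\rho_{jl}$, and
\begin{equation}\label{add}
\mu_{il}=\mu_{ij}+\mu_{jl}+
\|\{\mathbf z\mid(0,\mathbf z)\in\rho_{ij},\ (\mathbf z,0)\in\rho_{jl}\}\|.
\end{equation}

Colour the pair $i<j$ by its end modules, by $\alpha^\pm$ and, for each of our
systems, by $\rho_{ij}$ and the residue of $\mu_{ij}$ modulo $m$. The number of
colours has a computable bound which does not depend on $T$. So for a computable
$T$, Ramsey's Theorem gives $i<j<l$ whose three pairs have the same colour. The
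common maps $\alpha^\pm$ and the common relations $\rho$ are then idempotent.

Suppose that $[j,l]$ has size at most that of $[i,j]$; the other case is
symmetric. Let $X'$ be obtained from $X$ by replacing $[i,l]$ with $[i,j]$. The
relations $\rho$ are unchanged. So $h(X)=h(X')+v$, where the coordinate of $v$
at $\theta$ is
\[\mu_{il}-\mu_{ij}=\mu_{jl}+\|N\|\]
and $N$ is the last group in \eqref{add}. This number is divisible by $m$.

To construct $Y$ we join the two ends of $[j,l]$ with a twist. Let
$\Z[\lambda]=\Z[x]/(x^2-x+1)$. It is free of rank $2$ over $\Z$, and
$\lambda(1-\lambda)=1$. Tensor $[j,l]$ with $\Z[\lambda]$ and impose
$z_l=\lambda z_j$. Since $\alpha^\pm$ are idempotent, $\lambda-\alpha^+$ and
$1-\lambda\alpha^-$ are invertible. So \eqref{seg} determines $z_j$, and hence
the output, as a linear function of the input. This defines an object $Y$. Its
size is twice that of $[j,l]$, hence less than that of $X$.

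The solutions of $\theta$ in $Y$ are the solutions in the extended segment with
$\mathbf z_l=\lambda\mathbf z_j$. Let us keep the names $\rho$ and $N$ for their
extensions to $\Z[\lambda]$. If $(\mathbf z,\lambda\mathbf z)\in\rho$, then
$(\lambda\mathbf z,\lambda^2\mathbf z)\in\rho$, and so
$(\mathbf z,\lambda^2\mathbf z)\in\rho$ by idempotence. Subtracting, we get
$(0,\mathbf z)\in\rho$, and then $(\mathbf z,0)\in\rho$. Thus
$(\mathbf z,\lambda\mathbf z)\in\rho$ if and only if $\mathbf z\in N$. It
follows that $h(Y)=2v$.

Finally, in case (L) the number $\|P_0/f(P_1)S_0\|$ is a linear function of $h$.
It is non negative on all objects and vanishes on $X$. Since
$2h(X)=2h(X')+h(Y)$, it vanishes on $X'$ and on $Y$.
\end{proof}

\begin{theorem}\label{fg}
If there is no wild step, the monoid
$\mathcal H=\{h(X)\mid X\text{ admissible}\}$ is finitely generated. Generators
can be computed from the rings $S_1\subseteq S_0$ and the systems.
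\end{theorem}

\begin{proof}
We use Lemma \ref{pump} twice. First take $m=1$, and let $s_1$ be the
corresponding bound from Theorem \ref{chains}. Let $\mathcal H_1$ be the finite
set of the vectors $h(X)$ with $X$ admissible of size at most $s_1$. A larger
admissible object either decomposes or satisfies $h(X)=h(X')+\frac12h(Y)$, with
$X'$ and $Y$ smaller. By induction, $\mathcal H$ lies in the rational cone
$\mathcal K$ generated by $\mathcal H_1$.

By Carath\'eodory's theorem and Cramer's rule, we can compute $m\ge1$ such that
every vector of $\mathcal K\cap m\Z^n$ is a sum of elements of $\mathcal H_1$.
Apply Lemma \ref{pump} with this $m$, and let $s_2$ be the new bound. An
indecomposable admissible object of size greater than $s_2$ has
$h(X)=h(X')+v$, where $X'$ is smaller and $v=\frac12h(Y)$ lies in
$\mathcal K\cap m\Z^n$. So the admissible objects of size at most
$\max(s_1,s_2)$ generate $\mathcal H$.
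\end{proof}

\section{Tame representation type}\label{S-tame}

We now return to the setting of the introduction.

\begin{theorem}\label{main}
Let $\Lambda$ be a finite ring, or a $\Z$-order in a semisimple $\Q$-algebra.
The following are equivalent.
\begin{enumerate}
\item $\Lambda$ is tame.
\item For all pp-pairs $\phi_1/\psi_1,\dots,\phi_n/\psi_n$ which are finite on
$\CC_\Lambda$, the multiplicative monoid
$\{(|\phi_i(M)/\psi_i(M)|)_{i\le n}\mid M\in\CC_\Lambda\}$ is finitely
generated.
\item The first order theory of $\CC_\Lambda$ is decidable.
\end{enumerate}
If these conditions hold, the generators in $(2)$ can be computed. If they fail,
every theory lying between that of all $\Lambda$-modules and that of
$\CC_\Lambda$ is undecidable.
\end{theorem}

\begin{proof}
When $\Lambda$ is an order, fix a maximal order $\Gamma\supseteq\Lambda$ and an
integer $d\ge1$ with $d\Gamma\subseteq\Lambda$. We use two general remarks.

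First, let $\Sigma$ be a finite set of primes. A family of
$\Lambda_p$-lattices $M_p$, $p\in\Sigma$, comes from a $\Lambda$-lattice if and
only if the modules $\Q M_p$ come from a single $\Q\Lambda$-module
\cite[\S5]{Re}.

Secondly, multiplication by $d$ on a lattice $M$ factors through $M\Gamma$,
which is a summand of a power of $\Gamma$. So if $F$ is an additive functor from
lattices to finitely generated abelian groups, the torsion of every $F(M)$ is
killed by the integer $e_F=d\,|{\rm tors}\,F(\Gamma)|$.

\smallskip
{\sl Step 1. $(1)$ implies $(2)$, with computable generators.} By Proposition
\ref{many} there is no wild step, for any $p$ and any $k$. A finite ring is the
product of its primary parts, and a pp-pair of $\coker f$ is a pp-pair of
$(P,f)$. So for finite rings the claim follows from Theorem \ref{fg}.

Let $\Lambda$ be an order, and let $F=\phi/\psi$ be finite on lattices. It is
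killed by $m=e_F$. We show that $F(M)$ is a pp-pair of $M/m'M$, for a computable
$m'$. We have $F(M)=N/\beta N'$, where $N$ and $N'$ are the solution groups in
$M$ of two linear systems over $\Lambda$, and $\beta$ is a coordinate
projection. So it is enough to treat $N/mN$ and $N'/mN'$. Let $N$ be the kernel
of $\alpha:M^a\to M^b$. As $M^a/N$ is torsionfree, $N/mN$ is the image of $N$ in
$(M/mM)^a$. Put $e=e_{\coker\alpha}$. If $\alpha\mathbf x=me\mathbf y$, then
$\mathbf y$ is torsion in $\coker\alpha$. Hence $e\mathbf y=\alpha\mathbf x'$
for some $\mathbf x'$, and $\mathbf x-m\mathbf x'\in N$. Thus $N/mN$ is the
image of the kernel of $\alpha$ on $(M/meM)^a$, as required.

Take one $m'$ for all the given pairs. For each prime $p$ dividing $m'$, choose
$k$ such that $p^k\Gamma_p\subseteq m'\Lambda_p$. Then $M_p/m'M_p$ is
$f(P_1)/m'f(P_1)$ for any admissible object $X$ with $M(X)\cong M_p$. So the
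exponent of $p$ in each invariant is a linear function of a suitable $h(X)$.

We include in $h(X)$ the numbers $\|P_0\eps\|$, where $\eps$ ranges over the
central primitive idempotents of $\Gamma/p^k\Gamma$. They determine $\Q M_p$.
Fix a $\Gamma$-lattice $N_j$ in each simple $\Q\Lambda$-module. The local
lattices come from a global one exactly when there are $n_j\in\N$ such that
\[\|P_0\eps\|=\sum_jn_j\,\|(N_j/p^kN_j)\eps\|\qquad
\text{for all $p\mid m'$ and all $\eps$.}\]
By Theorem \ref{fg}, these are homogeneous linear equations in the $n_j$ and in
the multiplicities of finitely many known generators. Their solutions in $\N$
form a monoid with a computable finite set of generators, by Gordan's lemma. The
monoid in (2) is a homomorphic image of it.

\smallskip
{\sl Step 2. $(1)$ implies $(3)$.} By the Baur--Monk theorem
\cite[Chapter 2]{Pr1}, every sentence is effectively equivalent to a Boolean
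combination of conditions $|F(M)|\ge n$, where $F=\phi/\psi$ is a pp-pair. For
lattices such a condition does not change if we replace $F$ by the finite pair
$F/ne_FF$. By Step 1 we can list the tuples of invariants which occur, truncated
at the largest $n$ in the sentence. This decides the sentence.

\smallskip
{\sl Step 3. An interpretation when $(1)$ fails.} Some primary part or
completion of $\Lambda$ is not tame, so it has a wild step by Corollary
\ref{few}. We claim that Proposition \ref{interp} then holds for $\CC_\Lambda$,
with $\Phi$ finite on $\CC_\Lambda$. This is clear for finite rings. For an
order, the structure $M\Gamma/p^kM\Gamma$ with the image of $M$ is pp-definable
in the lattice $M$, and it is the same for $M$ and for $M_p$. Moreover every
$\Lambda_p$-lattice becomes the completion of a faithful $\Lambda$-lattice when
we add a suitable $\Gamma_p$-lattice to it, and this does not change $\Phi$.

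\smallskip
{\sl Step 4. If $(1)$ fails, so does $(3)$.} The quasi-identities which hold in
all semigroups are recursively inseparable from those which fail in some finite
semigroup \cite{Gu,GL}. Use Proposition \ref{interp} with two endomorphisms. To
a quasi-identity in $\xi_1,\dots,\xi_l$ we attach the following sentence: if
$\rho_1,\rho_2$ are the graphs of maps $x,y$ on $\Phi$, then the restrictions of
$xy,xy^2,\dots,xy^l$ to $x\Phi$ satisfy the quasi-identity.

If the quasi-identity holds in all semigroups, the sentence holds in all
modules. Suppose that it fails for maps $\xi_i$ on a finite set $\Delta$. Take
the $K$-space with basis $\Delta\times\Z/(l+1)$, and put $y(a,i)=(a,i+1)$ and
$x(a,i)=(\xi_ia,0)$, where $\xi_0$ is the identity. The sentence fails in the
corresponding member of $\CC_\Lambda$. This also proves the last assertion of
the theorem.

\smallskip
{\sl Step 5. If $(1)$ fails, so does $(2)$.} By \cite{Ab} there is a finitely
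presented solvable group with an element $g\ne1$ which is trivial in every
finite quotient. Use Proposition \ref{interp} with one endomorphism for each
generator and one for each inverse. Consider the pp-pairs whose vanishing says
that the $\rho_i$ define an action of this group on $\Phi$. Among them are the
images of $\varrho-1$, for the relators $\varrho$. Add one further pair, the
image of $g-1$.

On $\CC_\Lambda$ the last pair vanishes whenever all the others do, because
$\Phi(M)$ is finite. If (2) held, inspection of the generators would bound the
logarithm of its order by a constant times the sum of the logarithms of the
other orders. But the group is amenable. On a F{\o}lner set $\Delta$ its
generators can be approximated by permutations, in such a way that each relator
moves $o(|\Delta|)$ points and $g$ fixes $o(|\Delta|)$ points. On $K^\Delta$ the
ranks of the $\varrho-1$ are then $o(|\Delta|)$, whereas that of $g-1$ is at
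least $(\frac12-o(1))|\Delta|$. This is a contradiction.
\end{proof}

\begin{remark}\label{usual}
A finite $\F_p$-algebra $\Lambda$ is tame in our sense exactly when
$\Lambda\otimes\overline{\F}_p$ is of finite or tame type in the sense of
\cite{Dr}. If the latter algebra is wild, a bimodule witnessing this is defined
over a finite field. It yields $2^{cn^2}$ modules of dimension $O(n)$, of which
restriction of scalars identifies at most $2^{O(n)}$ at a time. Conversely, if
$\Lambda$ has a wild step, the count in Proposition \ref{many} can be repeated
over every $\F_q$. For a fixed large $n$, the resulting $q^{cn^2}$ grows with
$q$ faster than is possible for direct sums of $O(n)$ modules taken from
finitely many one-parameter families.
\end{remark}

Let us come to group rings. We quote the following results. This is the only
place where a classification of lattices is used.

\begin{fact}\label{known}
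\begin{itemize}
\item[(a)] If $D$ is a cyclic $p$-group of order at most $p^2$, then $\Z_pD$ has
finitely many indecomposable lattices \cite[\S\S33, 34]{CR}.
\item[(b)] The orders $\Z_2C(2)^2$ and $\Z_2C(8)$ are tame. Their lattices were
classified by Nazarova (see \cite{Bu}) and by Yakovlev \cite{Ya} respectively;
see also \cite{Di}. In these classifications an indecomposable of rank $n$ is
specified by combinatorial data of length $O(n)$ and at most one polynomial over
$\F_2$ of degree $O(n)$. We use only the resulting bound $2^{o(n^2)}$.
\item[(c)] For $p$ odd, the theory of $\Z C(p^3)$-lattices is undecidable
\cite{T3}.
\end{itemize}
\end{fact}

\begin{theorem}\label{groups}
Let $G$ be a finite group. The theory of $\Z G$-lattices is decidable if and
only if, for every prime $p$, a Sylow $p$-subgroup of $G$ is cyclic of order at
most $p^2$, or is isomorphic to $C(8)$ or to $C(2)^2$.
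\end{theorem}

\begin{proof}
By the Krull--Schmidt theorem, a $p$-adic lattice of rank $n$ has at most $2^n$
direct summands up to isomorphism. Every lattice over a subgroup is a summand of
the restriction of the induced lattice. So tameness of $\Z_pG$ passes to
subgroups. If $D$ is a Sylow $p$-subgroup, every $\Z_pG$-lattice is a summand of
the lattice induced from its restriction to $D$. Hence $\Z_pG$ is tame if and
only if $\Z_pD$ is. The groups in the statement therefore have a decidable
theory, by Fact \ref{known}(a), (b) and Theorem \ref{main}.

The converse is due to Toffalori, and we include a short argument. A $p$-group
outside the list contains $C(16)$, or a non cyclic group of order $8$, or
$C(p)^2$ or $C(p^3)$ with $p$ odd. In the last case $\Z_pC(p^3)$ is not tame, by
Fact \ref{known}(c) and Theorem \ref{main}.

For each of the other groups $D$, the algebra $\Q_pD$ has five distinct central
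primitive idempotents $\eps_i$. Let $N=\bigoplus_i(\Z_pD\eps_i)^n$, so that
$N/\rad N=(\F_p^n)^5$. There are at least $p^{6n^2-O(1)}$ subspaces of dimension
$2n$ which project onto each of the five factors. The preimage $M$ of such a
subspace satisfies $\bigoplus_iM\eps_i=N$. So isomorphic preimages come from
subspaces in the same orbit of ${\rm GL}_n(\F_p)^5$, a group of order at most
$p^{5n^2}$. Thus $\Z_pD$ is not tame.
\end{proof}

We end with the groups that motivated the problem. A {\sl crystallographic group
with point group $G$} is an extension by $G$ of a lattice on which $G$ acts
faithfully.

\begin{cor}
The class of crystallographic groups of all dimensions with point group $G$ has
a decidable theory if and only if $G$ satisfies the condition of Theorem
\ref{groups}.
\end{cor}

\begin{proof}
Such a group is uniformly definable in its lattice, with the $|G|^2$ values of a
cocycle as parameters. The cocycle identity and the faithfulness of the action
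are first order conditions. This gives decidability.

Conversely, the lattice is the centralizer of the $|G|$-th powers. So it is
uniformly definable in the group, with coset representatives as parameters. The
lattices in Step 3 of the proof of Theorem \ref{main} were chosen to be
faithful, and so the argument of Step 4 applies.
\end{proof}

\end{document}
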